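\documentclass{amsart}
\usepackage{amssymb, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmBM}{Theorem \ref{BMuws}}
\newtheorem*{thmcrit}{Theorem \ref{crit}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cl}{\overline}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\AR}{AR}
\numberwithin{equation}{section}

\begin{document}

\title{Conformal Dimension and the Trace of Spatial Brownian Motion}
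\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the trace of Brownian motion in $\R^3$ almost surely has conformal dimension 1. This settles the three-dimensional case of a problem of Binder, Hakobyan, and Li. The proof starts from Kinneberg's discrete UWS property, which asks that boundedly many points block all discrete paths across any annulus. We show that a compact doubling space has conformal dimension at most 1 as soon as a weak form of this condition holds at most scales around each point. We verify the weaker condition for the Brownian trace by a comparison with the Gaussian free field and a resampling argument.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a standard Brownian motion in $\R^d$, started at the origin. Its trace is the compact set $W[0,1]$, with the Euclidean metric. For every $d\geq 2$ the trace has Hausdorff dimension 2, but its topology depends on $d$. When $d \geq 4$ it is an arc. When $d=3$ the path has double points in every time interval, so the trace contains loops near each of its points \cite{MP}.

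We are interested in how far the dimension of this set can be lowered by a quasisymmetric map. The relevant invariant is Pansu's conformal dimension \cite{Pan}, denoted $\Cdim$, which is the infimum of the Hausdorff dimensions of all quasisymmetric images. It is known for only a few random spaces. Binder, Hakobyan, and Li \cite{BHL} proved that the graph of linear Brownian motion has conformal dimension $3/2$, so its dimension cannot be lowered at all. Miller and Tian showed that the Brownian sphere and the Brownian tree have conformal dimensions 2 and 1 \cite{MTs, MTt}. Rossi and Suomala \cite{RS} showed that the dimension of fractal percolation can be lowered.

In \cite[Section 9]{BHL}, Binder, Hakobyan, and Li ask for the conformal dimension of the Brownian trace in each $\R^d$, and they conjecture that it equals 1 when $d$ is sufficiently large. For $d=3$ we know of no published bounds other than the trivial ones, 1 and 2. Our main result gives the value in this case.

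\begin{theorem}\label{main}
If $W$ is a Brownian motion in $\R^3$, then $\Cdim(W[0,1])=1$ almost surely.
\end{theorem}

The idea we build on comes from Kinneberg's work on boundaries of John domains \cite{Kin}, which in turn discretizes a condition of Carrasco \cite{CP14} and Keith--Kleiner on uniformly well-spread (UWS) cut points. A space has the \emph{discrete UWS property} if all discrete paths across an annulus can be blocked by a bounded number of points, at every location and scale. Each blocking point is then surrounded by many further annuli, which are blocked in the same way. Spreading a weight evenly over $L$ of them reduces its $p$-mass by a factor of order $L^{1-p}$, and this bounds the Ahlfors-regular conformal dimension by 1 \cite[Theorem 1.4]{Kin}.

That theorem does not apply to the Brownian trace, whose Ahlfors-regular conformal dimension is 3 (see Section \ref{ARsec}). We therefore introduce a \emph{mean UWS property}, in which a small proportion of the scales around each point may be arbitrarily bad. Theorem \ref{main} is a consequence of the next two statements.

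\begin{theorem}\label{BMuws}
If $W$ is a Brownian motion in $\R^3$, then $W[0,1]$ almost surely has the mean UWS property.
\end{theorem}

\begin{theorem}\label{crit}
Every compact, doubling metric space $X$ with the mean UWS property has $\Cdim(X)\leq 1$.
\end{theorem}

Theorem \ref{crit} is proved in Section \ref{meansec}. Uniform modulus estimates are not available, so we construct the new metric directly. Quasisymmetric metrics have been built from weights by Keith and Laakso \cite{KL} and Carrasco \cite{CP13}, and for random spaces in \cite{MTs, MTt}. Conditions imposed on only a proportion of scales are familiar from mean porosity \cite{KR}.

For Theorem \ref{BMuws} we need cut sets for the trace, and we find them in two steps. In Section \ref{obssec} we show that sparse independent obstacles break the trace into small pieces. This combines Lupu's coupling of random walks with the free field \cite{Lup} and a differential inequality in the style of Aizenman and Grimmett \cite{AG}. The level of the free field is also traded against independent noise in \cite{DGRSY}. In Section \ref{BMsec} we resample the path near the obstacles so that each can be replaced by finitely many points, and we deduce the theorem. Section \ref{ARsec} contains a remark and two questions.

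\section{Definitions and background}

We write $B(x,r)$ and $\cl B(x,r)$ for open and closed balls. Neighborhoods of sets are open. A metric space is doubling if each ball can be covered by a bounded number of balls of half the radius. A discrete $\delta$-path is a finite sequence of points whose consecutive distances are at most $\delta$. Throughout the paper,
$$r_j = 1000^{-j}, \qquad j = 0,1,2,\ldots.$$
From now on $W$ is a Brownian motion in $\R^3$, and $R=W[0,\infty)$. By transience, $R$ is closed. We use standard facts about $W$ from \cite{MP}.

\subsection{Conformal dimension}
A metric $d'$ on $(X,d)$ is quasisymmetric to $d$ if there is a homeomorphism $\eta$ of $[0,\infty)$ with
$$\frac{d'(x,y)}{d'(x,z)} \leq \eta\left(\frac{d(x,y)}{d(x,z)}\right)$$
for all distinct $x,y,z$. Then $\Cdim(X)$ is the infimum of $\dim_H(X,d')$ over these metrics. It is at least 1 if $X$ is connected and has more than one point. The Ahlfors-regular conformal dimension $\Cdim_{\AR}(X)$ is obtained by allowing only Ahlfors regular $d'$; see \cite{MT10}.

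\subsection{Cuts}
A shell is a set $\cA=\cl B(x,b)\setminus B(x,a)\subset\R^3$ with $0<a<b$. A \emph{finite cut} in $\cA$ of a closed set $F\subset \R^3$ is a pair of closed sets $(F_0,F_1)$ with
$$F=F_0\cup F_1,\qquad F_0\subset B(x,b),\qquad F_1\cap \cl B(x,a)=\emptyset,\qquad \#(F_0\cap F_1)<\infty.$$
Its size is $\#(F_0\cap F_1)$. Whether there is a cut of a given size depends only on $F\cap\cA$. Since components and quasi-components agree in a compact metric space, there is a cut of size 0 exactly when no continuum in $F\cap\cA$ meets both boundary spheres. Events defined by the existence of cuts are analytic, and hence measurable for the completed measures that we use.

\subsection{Random walks and the free field}
We regard $\Z^3$ together with its edges as a subset of $\R^3$, and lattice paths include their edges. Let $S$ be a simple random walk from 0, linearly interpolated. Let $\phi$ be the Gaussian free field on this metric graph. On the vertices it is the centered Gaussian field whose covariance is the inverse of the graph Laplacian. On each edge it is the linear interpolation plus an independent Brownian bridge. We need four known facts.

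\begin{enumerate}
\item[(F1)] For fixed $t_0$ and each $N$, one can couple $S$ and $W$ so that, with probability tending to 1 as $N\to\infty$, we have $|N^{-1}S(3N^2t)-W(t)|\leq N^{-1/3}$ for all $t\leq t_0$ \cite[Chapter 7]{LL}.

\item[(F2)] There is $\gamma>0$ such that for large $N$, with probability at least $1-N^{-3}$, the walk $S$ stopped on leaving $B(0,N^{4/5})$ is \emph{hittable}. This means that an independent walk from any vertex of $\cl B(0,N^{7/10})$, stopped in the same way, meets it with probability at least $1-N^{-\gamma}$.

\item[(F3)] There is $c_1>0$ such that for $h>0$ and $\rho\geq2$, the probability that $\{\phi\geq h\}$ contains a lattice path from 0 to distance $\rho$ is at most $\exp(-c_1h^2\rho/\log\rho)$ \cite[Corollary 1.2 and Theorem 1.4]{DPR}.

\item[(F4)] There is $c_2>0$ such that for each $N$ one can couple $\phi$, $S$, a random vertex $y\in\cl B(0,N)$, and an event $G$ with $\PP(G)\geq c_2$, in such a way that $S$ is independent of $(y,\one_G)$, and on $G$ the path $y+S$ lies in $\{\phi\geq -N^{-1/2}\}$.
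\end{enumerate}

Fact (F2) is \cite[Lemma 4.6]{Koz}, restated in \cite[Lemma 3.2]{SS}, for the annulus with radii $N^{3/4}$ and $N^{4/5}$. That lemma produces an intersection in the annulus, even with the loop erasure of $S$, for a second walk started at 0. Harnack's inequality allows the other starting points.

Fact (F4) follows from Lupu's coupling \cite{Lup}, recalled in \cite[Section 1]{DPR}, in which the metric graph interlacement at level $h^2/2$ lies in $\{\phi\geq -h\}$. Take $h=N^{-1/2}$. The number of trajectories that enter $\cl B(0,N)$ is Poisson with mean bounded below, and after entering they are independent simple random walks \cite{Szn}. We let $G$ be the event that there is such a trajectory, and we choose one at random.

\section{The mean UWS property}\label{meansec}

Let $(X,d)$ be a metric space, $K\in\N$, and $0<t\leq s<1$. We say that a pair $(z,j)$ is \emph{$(K,s,t)$-blocked} if there is $Z\subset B(z,2r_j)$ with $\#Z\leq K$ such that every discrete $tr_j$-path from $B(z,r_j)$ to $X\setminus\cl B(z,2r_j)$ meets the $sr_j$-neighborhood of $Z$. The scale $j$ is \emph{$(K,s,t)$-good at $x$} if $(z,j)$ is $(K,s,t)$-blocked for every $z\in B(x,10r_j)$. Otherwise it is \emph{bad at $x$}. A good scale remains good if $K$ or $s$ is increased, or if $t$ is decreased.

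\begin{definition}\label{meandef}
The space $X$ has the mean UWS property if there is a countable set $E\subset X$ with the following property. For each $\theta>0$ there is $K$ such that, for each $s\in(0,1)$, there is $t\in(0,s]$ with
$$\limsup_{n\to\infty}\frac1n\,\#\{0\leq j<n : j \text{ is $(K,s,t)$-bad at } x\}\leq\theta \quad\text{for all } x\in X\setminus E.$$
\end{definition}

The discrete UWS property of \cite{Kin} implies this condition, with a single $K$, with $t=s$, and with every small scale good.

\begin{thmcrit}
Every compact, doubling metric space $X$ with the mean UWS property has $\Cdim(X)\leq 1$.
\end{thmcrit}

The proof uses three lemmas. Fix $p>1$. After scaling by a power of 1000, we may assume that $\diam(X)<1$. Let $D$ be such that each $B(z,r_j)$ is covered by at most $D$ balls of radius $r_{j+2}$ with centers in $B(z,r_j)$. We choose further constants in the following order.
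\begin{enumerate}[(i)]
\item Let $K_1$ correspond to $\theta=1/2$ in Definition \ref{meandef}.
\item Let $L\geq2$ be an integer with $2K_1L^{1-p}\leq e^{-1}$.
\item Let $K_2\geq K_1$ correspond to $\theta_2=1/(10L(1+\log 2D))$.
\item Let $m\geq3$ be an integer with $(1+\log 2K_2)/(m-1)\leq 1/(10L)$.
\item Let $s=r_m$, and let $t\leq s$ work for both $K_1$ and $K_2$.
\end{enumerate}

A pair $(z,j)$ has type 1 if it is $(K_1,s,t)$-blocked. It has type 2 if it is $(K_2,s,t)$-blocked and not of type 1. All other pairs have type 3. To each pair we attach a set $U\subset \cl B(z,2r_j)$, a finite set $Z\subset B(z,2r_j)$, and for each $y\in Z$ a set $J(y)$ of at least two integers in $(j,j+m]$.

For types 1 and 2, let $Z$ be a blocking set with at most $K_1$ or $K_2$ points, respectively. Let $U$ consist of the endpoints of the discrete $tr_j$-paths that start in $B(z,r_j)$ and avoid the $r_{j+m}$-neighborhood of $Z$. If $(y,i)$ has type 1 for at least $L$ values of $i\in(j,j+m]$, let $J(y)$ be the first $L$ of them, and call this choice \emph{short}. Otherwise let $J(y)=\{j+m-1,j+m\}$, and call this choice \emph{long}.

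For type 3, let $U=\emptyset$, let $Z$ be the set of at most $D$ centers described above, and let $J(y)=\{j+1,j+2\}$. We call this choice \emph{crude}.

In all cases, the pairs $(y,i)$ with $y\in Z$ and $i\in J(y)$ are the \emph{successors} of $(z,j)$. The first lemma expresses the averaging argument of \cite{CP14,Kin} in terms of functions. Empty maxima are 0.

\begin{lemma}\label{cutoff}
There are functions $f_{z,j}\colon X\to[0,1]$, equal to $1$ on $B(z,r_j)$ and to $0$ outside $B(z,3r_j)$, such that whenever $d(x,x')\leq tr_j$,
$$|f_{z,j}(x)-f_{z,j}(x')|\leq\max_{y\in Z,\ i\in J(y)}\frac{|f_{y,i}(x)-f_{y,i}(x')|}{\#J(y)}.$$
\end{lemma}

\begin{proof}
The families $(f_{z,j})$ of $[0,1]$-valued functions with the prescribed values 1 and 0 form a complete metric space under the supremum distance. We look for a solution of
\begin{equation}\label{fixed}
f_{z,j}=\max\Big\{\one_U,\ \max_{y\in Z}g_y\Big\},\qquad g_y=\frac1{\#J(y)}\sum_{i\in J(y)}f_{y,i}.
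\end{equation}
The function $g_y$ equals 1 on $B(y,r_{\max J(y)})$ and vanishes outside $B(y,3r_{j+1})$. Hence the right side of \eqref{fixed} has the prescribed values. At a given point $x$, all terms of $g_y$ are prescribed except for at most one, namely the term with $r_i\leq d(x,y)<3r_i$. So the right side defines a contraction with constant $1/2$, and there is a solution.

Suppose that $d(x,x')\leq tr_j \leq r_{j+m}$. If one of the two points is in $U$, then the other is in $U$ or in the $r_{j+m}$-neighborhood of $Z$, and $f_{z,j}=1$ at both. Otherwise $f_{z,j}=\max_y g_y$ at both points. If $f_{y,i}$ and $f_{y,i'}$ both distinguished $x$ from $x'$, with $i<i'\leq j+m$, then we would have $d(x,x')\geq r_i-3r_{i'}>r_{j+m}$. Thus at most one term of each $g_y$ does so, which gives the inequality.
\end{proof}

We organize these functions in a weighted rooted tree. Each vertex $v$ has a label $(z_v,j_v)$, and different vertices may have the same label. We call $j_v$ the level of $v$, and we write
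$$f_v=f_{z_v,j_v},\qquad q(v,x)=\max\{1,\ d(z_v,x)/(4r_{j_v})\}.$$
Let $P_j$ be a maximal $r_j$-separated set in $X$. By doubling, there are $c_0,A_0>0$ such that $\sum_{y\in P_{j_v+1}}c_0\,q(v,y)^{-A_0}\leq1/2$ for every label. Put $\Gamma=3+\log(4DK_2)$. Choose $A>0$ large, and then $0<\tau\leq2^{-A-1}$ small, so that
\begin{equation}\label{tau}
\tau^pc_0^{-1}q^{A_0-Ap}\leq e^{-\Gamma(1+\log_2q)}\qquad\text{for all } q\geq1.
\end{equation}

The root has level 0, an arbitrary center, and weight 1. A vertex $v$ of weight $w(v)$ has two kinds of children. For each successor $(y,i)$ of its label, it has a \emph{main} child with label $(y,i)$ and weight $w(v)/\#J(y)$. For each $y\in P_{j_v+1}$, it has an \emph{auxiliary} child with label $(y,j_v+1)$ and weight $\tau q(v,y)^{-A}w(v)$. Define
$$d'(x,y)=\sup_v\, w(v)\,|f_v(x)-f_v(y)|.$$

\begin{lemma}\label{metric}
The function $d'$ is a metric quasisymmetric to $d$. There are constants $C$ and $k$ such that for each $x\in X$ and $n\geq k$, some vertex $v$ of level $n$ has $d(z_v,x)<r_n$ and $d'(z_v,x)\leq Cw(v)$.
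\end{lemma}

\begin{proof}
Let $a(v,x)=w(v)q(v,x)^{-A}$. If $v$ is a main child of $u$, then $d(z_u,z_v)\leq2r_{j_u}$, and so $q(u,x)\leq q(v,x)$. If $v$ is an auxiliary child, then $q(u,x)\leq2q(u,z_v)q(v,x)$. In both cases $a(v,x)\leq a(u,x)/2$. Each step raises the level by at most $m$. It follows that
$$M(x,n)=\sup\{a(v,x): j_v\geq n\}$$
is attained at a level in $[n,n+m)$, that $M(x,0)=1$, and that $M(x,n+m)\leq M(x,n)/2$.

Let $\kappa=\tau2^{-A}$. Every vertex $u$ has an auxiliary child $v$ with $d(z_v,x)<r_{j_v}$. For this child $q(u,z_v)\leq2q(u,x)$, so $w(v)=a(v,x)\geq\kappa a(u,x)$. By iteration, for each $n'\geq n+m$ there is a vertex $v$ of level $n'$ with
\begin{equation}\label{spawn}
d(z_v,x)<r_{n'},\qquad w(v)=a(v,x)\geq\kappa^{n'-n}M(x,n).
\end{equation}
In particular, the non-increasing sequence $M(x,\cdot)$ satisfies
\begin{equation}\label{decay}
\kappa^mM(x,n)\leq M(x,n+m)\leq M(x,n)/2.
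\end{equation}

If $d(x,y)\geq r_n$, then the vertex in \eqref{spawn} with $n'=n+m$ has $f_v(x)=1$ and $f_v(y)=0$. Thus $d'(x,y)\geq\kappa^mM(x,n)$.

Choose $k\geq m$ with $r_k\leq t$, and suppose that $d(x,y)\leq r_{n+k}$. Lemma \ref{cutoff} applies at every level below $n$, so the supremum defining $d'(x,y)$ can be restricted to levels at least $n$. If $f_v(x)\neq f_v(y)$, then $q(v,x)=1$ or $q(v,y)=1$. Also $q(v,x)\leq2q(v,y)$ at levels below $n+m$. Therefore
\begin{equation}\label{upper}
d'(x,y)\leq\max\{M(x,n),M(y,n)\}\leq2^AM(x,n).
\end{equation}

Combining these bounds with \eqref{decay} and $d'\leq1$, we find that $d'(x,y)$ is uniformly comparable to $M(x,n)$ when $r_n\leq d(x,y)<r_{n-1}$. So $d'$ is a metric, and by \eqref{decay} it is quasisymmetric to $d$, with $\eta(u)=C\max\{u^\alpha,u^{1/\alpha}\}$ for some $C,\alpha>0$. The last assertion follows from \eqref{spawn} and \eqref{upper}, with $n-k$ and $n$ in place of $n$ and $n'$.
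\end{proof}

To estimate the dimension, we compare $w^p$ with a mass $\pi$ on the tree. The root has mass 1. A main child of $v$ has mass $\pi(v)/(2\,\#Z\,\#J(y))$, and an auxiliary child has mass $c_0q(v,y)^{-A_0}\pi(v)$. The children of $v$ have total mass at most $\pi(v)$, and no vertex of level $n$ descends from another. Hence
\begin{equation}\label{mass}
\sum_{j_v=n}\pi(v)\leq1.
\end{equation}

\begin{lemma}\label{count}
For each $x\in X\setminus E$ there is $n(x)$ such that $w(v)^p\leq\pi(v)$ whenever $v$ has level $n\geq n(x)$ and $d(z_v,x)<r_n$.
\end{lemma}

\begin{proof}
Let $v_0,\ldots,v_g=v$ be the path from the root, with labels $(z_i,j_i)$. Let $N_s,N_l,N_c,N_a$ count its short, long, crude, and auxiliary steps. Put $q_i=q(v_i,z_{i+1})$, which equals 1 for a main step, and let
$$Q=\sum_{\text{auxiliary steps } i}(1+\log_2q_i)\geq N_a.$$

The ratio $w(v)^p/\pi(v)$ is a product over the steps. By \eqref{tau}, the auxiliary steps contribute at most $e^{-\Gamma Q}$. A main step contributes $2\,\#Z\,(\#J)^{1-p}$, and $2\,\#Z\leq2D$ if the step is crude. A short step ends at a pair of type 1. So a main step that directly follows it is not crude and has $2\,\#Z\leq2K_1$. We combine this factor with the factor $L^{1-p}$ of the short step and use (ii).

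Every remaining non-crude main step has $2\,\#Z\leq2K_2$. Going back from it through crude steps, we reach the root, a long step, or an auxiliary step. There are therefore at most $1+N_l+N_a$ such steps, and
\begin{equation}\label{ratio}
\log\frac{w(v)^p}{\pi(v)}\leq-N_s+N_c\log2D+(1+N_l+Q)\log2K_2-\Gamma Q.
\end{equation}

We now relate the steps to the scales at $x$. Call $j\in[0,n]$ \emph{displaced} if some step with $j_i\geq j$ has $q_i>2^{j_i-j}$. At most $Q$ integers are displaced. If $j$ is not displaced and $v_h$ is the first vertex of level at least $j$, then
$$d(z_h,x)\leq r_n+\sum_{h\leq i<g}4q_ir_{j_i}\leq r_j+4r_j\sum_{l\geq0}(2/1000)^l<10r_j.$$
This has two consequences for large $n$. First, a crude step starts at a level that is either displaced or $(K_2,s,t)$-bad at $x$, so $N_c\leq2\theta_2n+Q$.

Second, if $j\in(j_i,j_{i+1}]$ is $(K_1,s,t)$-good at $x$ and not displaced, then $(z_{i+1},j)$ has type 1. Each interval $(j_i,j_{i+1}]$ contains at most $L$ such $j$. For short and long steps this follows from the choice of $J$, and the other steps have length at most 2. At least $2n/5$ scales in $(0,n]$ are $(K_1,s,t)$-good at $x$. Thus $L(N_s+N_l+N_c+N_a)\geq2n/5-Q$, and so
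$$-N_s\leq-\frac{2n}{5L}+N_l+N_c+2Q.$$

Finally, $N_l\leq n/(m-1)$. We insert these three bounds in \eqref{ratio}. The terms containing $Q$ cancel by the choice of $\Gamma$, and (iii) and (iv) give
$$\log\frac{w(v)^p}{\pi(v)}\leq-\frac{2n}{5L}+\frac{n}{5L}+\frac{n}{10L}+\log2K_2.$$
This is negative for large $n$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{crit}}]
Let $X_l=\{x\in X\setminus E: n(x)\leq l\}$ and $n\geq\max\{k,l\}$. By Lemmas \ref{metric} and \ref{count}, the set $X_l$ is covered by closed $d'$-balls of radii $Cw(v)$, where $v$ ranges over the vertices of level $n$ with $w(v)^p\leq\pi(v)$. These radii are at most $C2^{-n/m}$, and by \eqref{mass} their $p$-th powers have sum at most $C^p$. Hence $\dim_H(X_l,d')\leq p$. The sets $X_l$ cover $X$ up to a countable set, so $\dim_H(X,d')\leq p$. Since $p>1$ was arbitrary, the theorem follows.
\end{proof}

\section{Random obstacles on the Brownian trace}\label{obssec}

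In this section $r$ tends to 0 through reciprocals of integers, and ``with high probability'' means with probability tending to 1.

\begin{prop}\label{obstacles}
Fix $c\in(0,1]$, $\delta>0$, and $t_0\in\N$. Let $\Sigma_r$ contain each point of $r\Z^3$ independently with probability $cr^{1/4}$, independently of $W$. Then, with high probability, every continuum in
$$W[0,t_0]\setminus\bigcup_{z\in\Sigma_r}B(z,10r)$$
has diameter less than $\delta$.
\end{prop}

We first prove the corresponding statement for the free field. Fix an integer $b\geq\max\{10,7/\gamma\}$, with $\gamma$ from (F2), and put $N=r^{-b}$ and $\ell=rN$. Let $\Sigma$ contain each point of $\ell\Z^3$ independently with probability $\e$, independently of $\phi$. For a fixed $L_0$, let $F(h,\e)$ be the probability of the event $\mathcal E$ that
$$\big(\{\phi\geq h\}\cap B(0,L_0N)\big)\setminus\bigcup_{z\in\Sigma}(z+[-\ell,\ell]^3)$$
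contains a lattice path of diameter at least $\delta N/2$.

\begin{lemma}\label{gff}
As $r\to0$, we have $F(-N^{-1/2},cr^{1/4})\to0$.
\end{lemma}

\begin{proof}
For $z\in\ell\Z^3$, let $\chi_z(y)=\prod_{i=1}^3(1-|y_i-z_i|/\ell)^+$. These functions are linear on each edge and have sum 1. We keep only the $O(r^{-3})$ of them that do not vanish on all of $B(0,L_0N)$. Define
$$\xi_z=\sum_{\text{edges }\{y,y'\}}(\phi(y)-\phi(y'))(\chi_z(y)-\chi_z(y')).$$
This is a centered Gaussian variable of variance $O(\ell)$. Its covariance with $\phi(y)$ is $\chi_z(y)$, at every point $y$ of the metric graph. Lowering $h$ by $u$ has the same effect on $\mathcal E$ as adding $u\sum_z\chi_z$ to $\phi$. By the Cameron--Martin formula, $F$ is smooth in $h$ and
$$-\partial_hF=\sum_z\EE[\one_{\mathcal E}\,\xi_z].$$

Let $\mathcal E_z\subset\mathcal E$ be the event that $\mathcal E$ holds after $z$ is added to $\Sigma$. It depends only on $\Sigma$ and on the values of $\phi$ where $\chi_z=0$. So it is independent of $\xi_z$, and we may replace $\mathcal E$ by $\mathcal E\setminus\mathcal E_z$ in the term indexed by $z$. Also, $F$ is a polynomial in $\e$, and Russo's formula gives $\sum_z\PP(\mathcal E\setminus\mathcal E_z)\leq-\partial_\e F$. Truncating each $\xi_z$ at $\lambda=\sqrt\ell\log N$, we obtain for small $r$ and all $h,\e$ that
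$$-\partial_hF\leq-\lambda\,\partial_\e F+\sum_z\EE\big[|\xi_z|\,;\,|\xi_z|>\lambda\big]\leq-\lambda\,\partial_\e F+N^{-1}.$$

We integrate along the segment from $(-N^{-1/2},cr^{1/4})$ to $(h_1,0)$, where
$$h_1=-N^{-1/2}+\frac{cr^{1/4}}{\lambda}=N^{-1/2}\Big(\frac{cr^{-1/4}}{\log N}-1\Big)\geq N^{-1/2}r^{-1/5}.$$
This gives $F(-N^{-1/2},cr^{1/4})\leq F(h_1,0)+N^{-1}$. By (F3) and a union bound, $F(h_1,0)\leq CN^3\exp(-c'r^{-2/5}/\log N)$ for some $C,c'>0$. This tends to 0 because $N=r^{-b}$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{obstacles}}]
Write $S_N(t)=N^{-1}S(3N^2t)$, and couple $S$ with $W$ on $[0,t_0+1]$ by (F1), independently of $\Sigma_r$. Divide $[0,t_0]$ into intervals $I_i=[(i-1)r^3,ir^3]$, and let $I_i^+=[(i-2)r^3,(i+1)r^3]\cap[0,\infty)$. The following statements hold with high probability.
\begin{enumerate}[(a)]
\item $|S_N-W|\leq N^{-1/3}$ on $[0,t_0+1]$, and $\diam W(I_i^+)\leq r/2$ for all $i$.
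\item After each integer time $u\leq3N^2t_0$, the walk leaves $B(S(u),3N^{4/5})$ within $N^{17/10}$ steps.
\item For each such $u$, the walk $S(u+\cdot)-S(u)$ is hittable in the sense of (F2).
\end{enumerate}
Here (a) uses the H\"older continuity of $W$, and (b) and (c) follow from union bounds. Each $I_i$ corresponds to more than $N^{17/10}$ steps, since $b\geq10$.

We claim that with high probability, for all $i\leq k$,
\begin{equation}\label{stable}
W(I_i)\cap W(I_k)\neq\emptyset\quad\Longrightarrow\quad S_N(I_i^+)\cap S_N(I_k^+)\neq\emptyset.
\end{equation}
This is clear if $k\leq i+2$. Otherwise $I_i^+$ ends before $I_k$ begins. Consider the first step during $I_k$ at which $S$ is within $N^{7/10}$ of some $S(u)$, where $u$ is a step during $I_i$ that satisfies (b) and (c). This is a stopping time. It is finite if (a)--(c) and the left side of \eqref{stable} hold. By the strong Markov property, the walk then meets $NS_N(I_i^+)$ by the time it leaves $B(S(u),N^{4/5})$, except with probability $N^{-\gamma}$. By (b), this happens during $I_k^+$. There are $O(r^{-6})$ pairs $(i,k)$, and $N^{-\gamma}\leq r^7$, so the claim follows.

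Suppose that these events hold and that a continuum $H\subset W[0,t_0]$ of diameter at least $\delta$ avoids the obstacles. The sets $W(I_i)$ that meet $H$ have a connected intersection graph. By \eqref{stable}, the corresponding sets $S_N(I_i^+)$ have a connected union. By (a), this union has diameter at least $\delta/2$ and avoids $B(z,9r)$ for every $z\in\Sigma_r$.

If the proposition were false, there would therefore be $p_0>0$, $L_0$, and arbitrarily small $r$ for which the following event has probability at least $p_0$: the trace of $S$ contains a lattice path in $B(0,(L_0-1)N)$, of diameter at least $\delta N/2$, that avoids $B(Nz,9\ell)$ for all $z\in\Sigma_r$.

Now use the coupling (F4), with an independent $\Sigma$ of density $cr^{1/4}$. Let $\hat y$ be a point of $\ell\Z^3$ nearest to $y$. Given $G$, the pair $(S,(\Sigma-\hat y)/N)$ has the law of $(S,\Sigma_r)$. If the event above holds for this pair, then translating the path by $y$ shows that $\mathcal E$ holds with $h=-N^{-1/2}$. Thus $F(-N^{-1/2},cr^{1/4})\geq c_2p_0$, which contradicts Lemma \ref{gff}.
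\end{proof}

\section{Conformal dimension of the Brownian trace}\label{BMsec}

\subsection{Visits to concentric shells}
Let
$$T=\{1/10\leq|y|\leq20\},\qquad\Omega=\{1/20\leq|y|\leq40\},$$
and write $T(x,\rho)=x+\rho T$ and $\Omega(x,\rho)=x+\rho\Omega$. The shells $\Omega(x,\rho r_j)$, $j\geq0$, are disjoint. A \emph{visit} to $(x,\rho)$ begins when $W$ hits $T(x,\rho)$ and ends when $W$ next hits $\partial\Omega(x,\rho)$. The following visit begins at the next return to $T(x,\rho)$. There are finitely many visits, and they cover $R\cap T(x,\rho)$.

Let $V(x,\rho)$ be the sequence of visits, carried to $\Omega$ by translation and Brownian scaling. Let $\nu$ be the law of $V(0,1)$ for a Brownian motion started at $(100,0,0)$. The next lemma is a form of the usual near-independence of concentric shells.

\begin{lemma}\label{scales}
For all $\theta,H>0$ there is $\beta>0$ such that if $\nu(\mathcal B)\leq\beta$, $|x|\geq100\rho$, and $n\geq1$, then
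$$\PP\big(\#\{0\leq j<n: V(x,\rho r_j)\in\mathcal B\}\geq\theta n\big)\leq2e^{-Hn}.$$
\end{lemma}

\begin{proof}
List the visits to all $n$ shells in order of time, and let $\mathcal N$ be their number. The function $g(y)=|y-x|^{-1/2}$ is strictly superharmonic away from $x$. By scaling and symmetry, there is an absolute $\lambda<1$ such that the expected value of $g$ at the end of a visit is at most $\lambda$ times its value at the start. Moreover, $g(W)$ is a nonnegative supermartingale, and $g\geq g(0)$ at the end of every visit. Hence $\PP(\mathcal N\geq k)\leq\lambda^k$. Choose an integer $D$ with $\lambda^D\leq e^{-H}$.

The \emph{itinerary} records the spheres on which each visit starts and ends. There are at most $4^k$ possible itineraries of length $k$. Let $\iota$ be a pair consisting of a sphere of $\partial T$ and a sphere of $\partial\Omega$. Let $\mu_\iota$ be the law of a visit started uniformly on the first sphere, restricted to the event that it ends on the second.

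Before each visit, the distance to $x$ changes by a factor of at least 2. For Brownian motion started that far from a sphere, the hitting measure has density between $1/C$ and $C$ with respect to the uniform probability, where $C$ is absolute. So on the event of a given itinerary of length $k$, the joint law of the rescaled visits is at most $C^k$ times the corresponding product of measures $\mu_\iota$. In the same way, for any possible itinerary of length $k$ for a single shell, $\nu$ is at least $C^{-k}/2$ times the corresponding product. The factor $1/2$ accounts for the final escape to infinity. That product therefore gives $\mathcal B$ mass at most $2C^k\beta$.

Suppose that $\mathcal N\leq Dn$ and that at least $\theta n$ shells have their visit sequence in $\mathcal B$. Then at least $\theta n/2$ of these shells have at most $2D/\theta$ visits. We sum over the itinerary and over the set of these shells. For small $\beta$, the probability of this event is at most
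$$\sum_{k\leq Dn}(4C)^k\,2^n\,(2C^{2D/\theta}\beta)^{\theta n/2}\leq e^{-Hn}. \qedhere$$
\end{proof}

\subsection{Resampling near a sphere}
Let $\Sp$ be the unit sphere. For $0<\sigma<1/2$, let $\Theta=\{1-\sigma\leq|y|\leq1+\sigma\}$. Inside the visits to $(0,1)$ we mark the successive \emph{passages}, each running from a hit of $\Sp$ to the next hit of $\partial\Theta$. Given the rest of the path, the passages are independent Brownian motions conditioned on their exit points. Call a sequence of visits \emph{tidy} if no point of $\Theta$ lies on two different visits.

To \emph{resample}, we draw new passages independently from this conditional law. We accept them if the old and new sequences are both tidy, and otherwise we keep the old path. The old and proposed paths are exchangeable, and the acceptance rule is symmetric. So resampling preserves the law of Brownian motion. We define it at any $(x,\rho)$ with $|x|\geq100\rho$ by scaling. It does not alter the visits to shells disjoint from $\Omega(x,\rho)$.

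\begin{lemma}\label{neutral}
Suppose that $\Omega(x,\rho)$ lies in the interior of a shell $\cA$ and is disjoint from an open set $O$. If $R\setminus O$ has a cut of size $0$ in $\cA$, then this remains true after resampling at $(x,\rho)$.
\end{lemma}

\begin{proof}
We may assume that the proposal is accepted. Let $V_i$ and $V_i'$ be the images of the old and new visits. Let $Y$ be the closed set traced outside the open time intervals of the visits. The set $Y$ misses $x+\rho\Theta$, and $V_i$ agrees with $V_i'$ outside $x+\rho\Theta$. Together with tidiness, this gives $V_i'\cap Y=V_i\cap Y$ and $V_i'\cap V_k'=V_i\cap V_k$ for $i\neq k$. Each $V_i$ is connected, so it lies in one part of the given cut $(F_0,F_1)$. The sets
$$(F_h\cap Y)\cup\bigcup_{V_i\subset F_h}V_i',\qquad h=0,1,$$
form the required cut.
\end{proof}

For a sequence of visits $V$, let $p_\sigma(V)$ be the probability that, after resampling, the union of the visits has a finite cut in $T$.

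\begin{lemma}\label{surgery}
For $\nu$-almost every $V$, we have $p_\sigma(V)>0$ for all small $\sigma$.
\end{lemma}

\begin{proof}
The sphere $\Sp$ is covered by $O(\e^{-2})$ balls of radius $\e$, and each is hit with probability $O(\e)$. By Fatou's lemma, the trace meets $\Sp$ in a set of finite one-dimensional Hausdorff measure. Such a set has zero Newtonian capacity and is polar. The Markov property at rational times now shows that, almost surely, different visits are disjoint on $\Sp$.

Choose disjoint open cones $\mathcal C_i$ with vertex 0 such that $\mathcal C_i\supset V_i\cap\Sp$. By compactness, $V_i\cap\Theta\subset\mathcal C_i$ for all small $\sigma$. Then $V$ is tidy, and so is any proposal whose passages stay in their cones.

Let the $k$-th passage run from $y_k\in\Sp$ to $y_k'\in\partial\Theta$. The polarity argument also shows that the path has no double point on $\Sp$, so the $y_k$ are distinct. Each part of a visit that is not resampled lies strictly on one side of $\Sp$, except possibly for its endpoint $y_k$. We color these parts 0 if they are inside and 1 if they are outside. The two colors form disjoint compact sets. We will extend the coloring to suitable new passages.

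Near $y_k$, split a Brownian motion into its tangential part $W^\parallel$ and its independent normal part $W^\perp$, with the normal pointing to the side of $\Sp$ that contains $y_k'$. Planar Brownian motion on $[0,1]$ has cut times in $(0,1)$ \cite{Bur,Law}. So there are $a\in(0,1/2)$ and $L\geq2$ for which the following event has positive probability:
\begin{itemize}
\item $|W^\parallel|\leq L$ on $[0,1]$, and $W^\parallel[0,u)\cap W^\parallel(u,1]=\emptyset$ for some $u\in[a,1-a]$;
\item $|W^\perp|\leq L$ on $[0,1-a]$, $1\leq W^\perp\leq5L$ on $[a,1]$, and $W^\perp(1)\geq4L$.
\end{itemize}
Choose $\lambda>0$ so small that the balls $B(y_k,6L\lambda)$ are disjoint, lie compactly in their cones and in the interior of $\Theta$, and each meet only one color. Put $D_k=\cl B(y_k,2L\lambda)$. We require the $k$-th new passage to begin with the event above, scaled by $\lambda$. The conditioned motion is a Doob transform, so this has positive probability.

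The \emph{head} of the passage, up to time $u\lambda^2$, lies in $D_k$. If $\lambda$ is small, the passage lies strictly on the side of $y_k'$ during $[u\lambda^2,\lambda^2]$, and at time $\lambda^2$ its distance from $\Sp$ exceeds $3L\lambda$. From there, $y_k'$ can be reached inside $\Theta$ and the cone without meeting $\Sp$ or any $D_l$. Indeed, one can move radially to distance $\sigma/2$ from $\Sp$, follow the radial projection of the old passage, and move radially again. With positive probability the conditioned motion also reaches $y_k'$ under these constraints.

Suppose that all of this happens for every passage. Give each head the color of $y_k$, and give the remaining \emph{tail} the color of $y_k'$. A tail lies strictly on the side of its color, so it meets no tail or unchanged part of the other color. A head meets no unchanged part of the other color and no other passage, and it meets its own tail in one point. The two colors therefore form a finite cut.
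\end{proof}

\begin{prop}\label{cuts}
If $\cA$ is a shell with $0\notin\cA$, then almost surely $R$ has a finite cut in $\cA$.
\end{prop}

\begin{proof}
Take $\beta$ from Lemma \ref{scales} with $\theta=1/100$ and $H=600$. By Lemma \ref{surgery}, there are $\sigma$ and $c\in(0,1]$ with $\nu(p_\sigma<c)\leq\beta$. Fix concentric shells $\cA''\subset\cA'\subset\cA$, each in the interior of the next. Let $r\to0$ as in Section \ref{obssec}, and put $\mathcal Z=r\Z^3\cap\cA'$ and $\rho_j=r^{19/20}r_j$. Let $n$ be the largest multiple of 40 with $\rho_n\geq r$. For small $r$ we have $n\geq\log(1/r)/150$, so $e^{-Hn}\leq r^4$.

Let $\Sigma$ contain each point of $\mathcal Z$ independently with probability $r^{1/4}$, independently of $W$. With high probability, every $z\in\mathcal Z$ satisfies both of the following.
\begin{enumerate}[(a)]
\item Fewer than $n/100$ indices $j<n$ have $p_\sigma(V(z,\rho_j))<c$.
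\item Fewer than 40 points of $\Sigma$ lie in $B(z,100\rho_0)$.
\end{enumerate}
Indeed, $\#\mathcal Z=O(r^{-3})$, and each statement fails at a given $z$ with probability $O(r^4)$. For (b), note that the expected number of points in the ball is $O(r^{1/10})$.

When (b) holds, we choose a family of shells using $\Sigma$ alone. Assign ranks $0,\ldots,39$ to the points of $\Sigma$ so that points at distance less than $100\rho_0$ have different ranks. Offer a point $z$ of rank $i$ the shells $\Omega(z,\rho_j)$ with $in/40\leq j<(i+1)n/40$. Each of them surrounds $B(z,10r)$ without meeting it. Discard such a shell if it meets $B(z',10r)$ for some $z'\in\Sigma$, or if it meets a shell offered to a point $z'$ of higher rank.

Let $\Omega(z,\rho)$ be the smallest shell offered to $z$. The objects of a given $z'$ that can cause a discard lie in a closed ball of radius $\rho/25$, which meets at most two shells of $z$. Thus $z$ retains at least $n/40-80>n/100$ shells. All retained shells are disjoint, avoid the balls $B(z',10r)$, and lie in the interior of $\cA$.

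Resample independently in every retained shell, and do nothing if (b) fails. The new trace $R'$ has the law of $R$. Call $z\in\Sigma$ \emph{successful} if $R'$ has a finite cut in $T(z,\rho_j)$ for some retained index $j$. Given $W$ and $\Sigma$ satisfying (a) and (b), the points of $\Sigma$ are successful independently, each with probability at least $c$. By thinning further, we obtain $\Sigma^*\subset\Sigma$ that keeps each point independently with probability exactly $c$ given $(W,\Sigma)$, and that contains only successful points when (a) and (b) hold. Then $\Sigma^*$ is a Bernoulli subset of $\mathcal Z$ with density $cr^{1/4}$, independent of $W$.

Let $O=\bigcup_{z\in\Sigma^*}B(z,10r)$. A continuum in $R\setminus O$ that crosses $\cA$ contains one that crosses $\cA''$ inside $\cA''$. Obstacles centered outside $\cA'$ cannot meet the latter. So Proposition \ref{obstacles} and transience show that, with high probability, $R\setminus O$ has a cut of size 0 in $\cA$. By Lemma \ref{neutral}, $R'\setminus O$ then has such a cut $(F_0,F_1)$.

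For $z\in\Sigma^*$, let $(F_0^z,F_1^z)$ be a finite cut of $R'$ that makes $z$ successful. Here $F_0^z$ lies in the interior of $\cA$, and $F_1^z$ misses $B(z,10r)$. The closed sets
$$F_0\cup\bigcup_{z\in\Sigma^*}F_0^z\qquad\text{and}\qquad F_1\cap\bigcap_{z\in\Sigma^*}F_1^z$$
cover $R'$, and their intersection lies in $\bigcup_z(F_0^z\cap F_1^z)$. They form a finite cut of $R'$ in $\cA$. The probability that $R'$ has such a cut does not depend on $r$, so it equals 1.
\end{proof}

\subsection{Good scales at every point}
We can now prove the remaining part of the main theorem.

\begin{thmBM}
If $W$ is a Brownian motion in $\R^3$, then $W[0,1]$ almost surely has the mean UWS property.
\end{thmBM}

\begin{proof}
Let $X=W[0,1]$ and $E=\{0\}$. Let $\mathcal F$ be the finite family of shells
$$\{y : a-1/10\leq|y-z'|\leq a+1/10\},$$
where $z'\in\frac1{200}\Z^3$, $|z'|\leq11$, $a\in\{5/4,7/4\}$, and $\big||z'|-a\big|\geq1/4$. Their $1/100$-neighborhoods lie in $T$. For each $z'$, at least one value of $a$ is allowed. So for each $z$ with $|z|\leq10.5$, some member of $\mathcal F$ surrounds $B(z,1)$ and lies in $B(z,1.9)$.

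Fix $\theta>0$, and take $\beta$ from Lemma \ref{scales} with $H=4\log1000$. By Proposition \ref{cuts}, there is $K$ such that, with $\nu$-probability at least $1-\beta/2$, the trace has a cut of size at most $K$ in every $\cA\in\mathcal F$.

Fix $s\leq1/10$. For $t\leq\min\{s,1/100\}$, let $\mathcal G_t$ be the following event: for each $\cA\in\mathcal F$ there is $Z\subset\cA$ with $\#Z\leq K$ such that every discrete $t$-path in the trace between the two components of $\R^3\setminus\cA$ meets the $s/2$-neighborhood of $Z$. Such a path has a sub-path with the same property in $T$, so $\mathcal G_t$ depends only on the visits. If $(F_0,F_1)$ is a finite cut, then removing the $s/2$-neighborhood of $F_0\cap F_1$ leaves two sets at positive distance. Hence we can choose $t$ with $\nu(\mathcal G_t)\geq1-\beta$.

Fix $j_0\in\N$. There are $O(1000^{3n})$ points $x'\in r_{j_0+n}\Z^3$ with $100r_{j_0}\leq|x'|\leq j_0$. By Lemma \ref{scales} and the Borel--Cantelli lemma, almost surely for all large $n$, each of them has fewer than $\theta n$ indices $j\in[j_0,j_0+n)$ with $V(x',r_j)\notin\mathcal G_t$. This holds simultaneously for all $j_0$ and all rational $\theta$ and $s$.

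Let $x\in X\setminus\{0\}$. Choose $j_0$ with $101r_{j_0}<|x|<j_0-1$, and let $x'$ be a point of $r_{j_0+n}\Z^3$ nearest to $x$. Suppose that $j_0\leq j<j_0+n$ and $V(x',r_j)\in\mathcal G_t$. Each $z\in X\cap B(x,10r_j)$ is within $10.5r_j$ of $x'$. So there are at most $K$ points of $B(z,1.9r_j)$ whose $sr_j/2$-neighborhood meets every discrete $tr_j$-path in $X$ from $B(z,r_j)$ to $X\setminus\cl B(z,2r_j)$. Replace each of these points by a point of $X$ at distance less than $sr_j/2$, or omit it if there is none. This shows that $(z,j)$ is $(K,s,t)$-blocked in $X$. Thus $j$ is good at $x$, and the bad scales at $x$ have upper density at most $\theta$.
\end{proof}

The trace $W[0,1]$ is compact and doubling, so Theorems \ref{BMuws} and \ref{crit} give $\Cdim(W[0,1])\leq1$. It is also connected and has more than one point. This completes the proof of Theorem \ref{main}.

\section{Ahlfors-regular conformal dimension of the trace}\label{ARsec}

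The bad scales in Definition \ref{meandef} are needed, as a standard observation shows. Fix $\e>0$. The event that $W[0,\rho^2]$ is $\e\rho$-dense in $B(0,\rho)$ has a positive probability that does not depend on $\rho$. By Blumenthal's zero-one law, it almost surely occurs for arbitrarily small $\rho$. Thus $W[0,1]$ has a weak tangent that contains a ball of $\R^3$. As in the last remark of \cite{Kin}, it follows from \cite[Proposition 6.1.7]{MT10} that $\Cdim_{\AR}(W[0,1])\geq3$. The opposite inequality holds for every continuum in $\R^3$ \cite[Corollary 14.17]{Hein}. In particular, the trace does not have the discrete UWS property.

Our construction gives no uniform control on the distortion of $d'$ as $p\to1$, and it does not produce a map of the ambient space. This leaves two questions.

\begin{question}
Is it almost surely true that every quasisymmetric image of $W[0,1]$ has Hausdorff dimension strictly greater than 1?
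\end{question}

\begin{question}
Can the Hausdorff dimension of $W[0,1]$ be brought arbitrarily close to 1 by quasiconformal homeomorphisms of $\R^3$?
\end{question}

\end{document}
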